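\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,tikz}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\ve}{\varepsilon}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\EE}{\mathcal E}
\newcommand{\I}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\title{Lozenge tilings with oblique and serrated sides:\\ a continuum of universality classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We study uniformly random lozenge tilings of large domains in which a lattice side meets a wall that is oblique, or that carries a positive density of small cuts. The tiles near the corner live on a scale $N^\alpha$, where $\alpha$ is read off from the wall and can be any number in $(0,1)$. On this scale they converge to an explicit determinantal process. The limit is universal: the rest of the domain is arbitrary, provided it does not freeze the corner. We prove a similar theorem for a neck between a cut and two such walls, which gives a hard-edge counterpart of the discrete tacnode process.
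\end{abstract}

\section{Introduction and main results}

Lozenge tilings have been counted since MacMahon and treated as dimer models since Kasteleyn. More recently, random matrix theory has supplied the laws of their local fluctuations. For polygons whose sides follow the lattice, six processes are expected along the boundary of the liquid region \cite{ADPZ,AvM}: the Airy, Pearcey, tacnode, GUE-corners, cusp-Airy and discrete tacnode processes. Universality theorems have been proved for the Airy process \cite{AH}, the Pearcey process \cite{HYZ} and the GUE-corners process \cite{AG}. The last of these describes the turning point on a lattice side both of whose neighbours are lattice sides at $120^\circ$; see also \cite{JN,OR}.

Adler, Johansson and van Moerbeke \cite{AJvM} found the discrete tacnode process in a hexagon with two opposite cuts. They asked whether cuts create new statistics, and whether these are universal. We answer both questions affirmatively when the cuts are small and numerous, and also when a side is replaced by an oblique one. No finite list of processes then suffices. The turning point is drawn into a corner, and its fluctuation exponent varies continuously with the wall. The domains we treat have no known exact solution, even next to that corner.

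\medskip\noindent{\bf The collar.} The triangular lattice has vertices $(k,Y)$, with $k\in\mathbb Z$ and $Y\in\mathbb Z+k/2$, and steps $\nearrow\,=(1,\frac12)$, $\searrow\,=(1,-\frac12)$, $\uparrow$, $\downarrow$. A \emph{domain} is a finite tileable union of lattice triangles, with any topology. A \emph{collar} of width $N$ and height $M$ is the region in $0\le k\le N$ bounded by three curves (Fig.~1):
\begin{itemize}
\item the \emph{side}, from $O=(0,0)$ to $(0,M)$;
\item the \emph{roof}, made of $N$ steps $\nearrow$ from $(0,M)$;
\item the \emph{wall}, any self-avoiding path with steps $\nearrow,\searrow,\uparrow,\downarrow$ from $O$ to the line $k=N$ that stays in the sector $|Y|\le k/2$.
\end{itemize}
The \emph{word} of the wall has $\ve_k=1$ if its $k$th non-vertical step is $\searrow$, and $\ve_k=0$ if it is $\nearrow$. In the hexagon all letters are $1$. Two kinds of walls have a proportion $\alpha$ of ones. One is a zigzag along the line $Y=(\frac12-\alpha)k$. The other is a side in direction $\searrow$ in which a proportion $1-\alpha$ of the steps is replaced by unit cuts $\nearrow\downarrow$. This is the multi-cut side of \cite{AJvM}, with a number of cuts proportional to $N$.

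\begin{center}
\begin{tikzpicture}[scale=.36]
\draw[thick] (0,0)--(0,5)--(9,9.5);
\draw[thick] (0,0)--(1,-.5)--(3,.5)--(4,0)--(5,.5)--(5,-.5)--(6,0)--(7,-.5)--(9,.5);
\draw[dotted] (9,4.5)--(0,0)--(9,-4.5);
\draw[dashed] (9,.5)--(9,9.5);
\node[left] at (0,0) {$O$}; \node[left] at (0,3) {side};
\node[above left] at (5,7.4) {roof}; \node at (7,-1.6) {wall};
\node[right] at (9,6) {$k=N$};
\end{tikzpicture}

Fig.~1. A collar with word $100100100$. The sector is dotted.
\end{center}

Put a dot in each lozenge whose short diagonal is vertical. If this diagonal is $[Y,Y+1]$ on line $k$, give the dot the coordinate $y=Y-k/2$. If line $0$ carries $r$ dots, then line $k$ carries $n_k=r+\ve_1+\dots+\ve_k$ dots, denoted $y^{(k)}_1>y_2^{(k)}>\cdots$. For $i>r$, let $a_i$ be the first $k$ with $n_k=i$.

Call an infinite word \emph{admissible} if it has infinitely many zeros and its ones have positive upper density. We consider uniformly random tilings of domains $R_N$ containing collars of width $N$, height $M_N$ and word $\ve^N$. We assume, for some constants $c,C>0$:
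\begin{itemize}
\item[(H1)] $\ve^N_k\to\ve_k$ for each $k$, where $\ve$ is admissible;
\item[(H2)] $M_N\le CN$;
\item[(H3)] the expected number of dots on line $N$ with $y\ge0$ is at least $cN$.
\end{itemize}
Condition (H3) says that the rest of the domain does not freeze the part of the collar above the sector. The relevant scale is
\begin{equation}
\Pi_N=\exp\sum_{k\le N}\ve^N_k/k .
\end{equation}
It tends to infinity. It is of order $N^\alpha$ if $n_k=\alpha k+O(1)$.

\medskip\noindent{\bf The limiting process.} Let $W_n=\{x_1>\dots>x_n>0\}$ and $\Delta(s)=\prod_{i<j}(s_i-s_j)$. Write $y\prec x$ if $x_1>y_1>x_2>y_2>\cdots$, where $x$ has as many entries as $y$ or one more. For an admissible word put $\ZZ=\{m:\ve_m=0\}$ and
\begin{gather}
\kappa_k=\exp\sum_{m\in\ZZ,\,m\le k}\frac1m,\qquad \EE(z)=\prod_{m\in\ZZ}\Big(1+\frac zm\Big)e^{-z/m},\notag\\
F_k(s)=\kappa_k^{\,s}\prod_{m\in\ZZ,\,m>k}\frac{e^{s/m}}{1+s/(m-k)}.\label{F}
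\end{gather}
The function $F_k$ is analytic for $\Re s>-1$ and decays faster than any power on vertical lines. It is the Mellin transform $\int_0^\infty x^sw_k(x)dx$ of a smooth probability density $w_k$. With $Dw=-(xw)'$, define
\[
\psi_k(x)=\det\big[D^{\,n_k-i}w_k(x_j)\big]_{i,j=1}^{n_k}.
\]
Since $D$ multiplies Mellin transforms by $s$, Andr\'eief's identity gives
\begin{equation}\label{T}
T_k(s):=\int_{W_{n_k}}\det[x_j^{s_i}]\,\psi_k(x)\,dx=\Delta(s)\prod_iF_k(s_i).
\end{equation}

\begin{theorem}\label{thm:process}
Let $\ve$ be admissible, with $\ve_1=1$, and let $r=0$. There is a random array $X^\ve=(X^{(k)})_{k\ge1}$ whose first $k$ rows have joint density proportional to
\begin{equation}\label{dens}
\psi_k(x^{(k)})\,\one\{x^{(1)}\prec\dots\prec x^{(k)}\}.
\end{equation}
Its points form a determinantal process on $\mathbb N\times(0,\infty)$ with kernel
\begin{equation}\label{kernel}
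\begin{aligned}
\mathbb L^\ve(k,x;l,y)={}&-\one_{k>l}\one_{x>y}\frac{(x-y)^{k-l-1}}{(k-l-1)!}\\
&+\oint\frac{dz}{2\pi\I}\int_{\I\mathbb R}\frac{dw}{2\pi\I}\,
\frac{x^{z+k}}{y^{w+l+1}}\frac{(w+1)_l}{(z+1)_k}\frac{\EE(z)}{\EE(w)}\frac1{w-z}.
\end{aligned}
\end{equation}
Here $(z)_k=z(z+1)\cdots(z+k-1)$, and the $z$-contour encircles $-1,\dots,-k$ within $\Re z<0$.
\end{theorem}

The dot on the first line has the law of
\begin{equation}\label{first}
\prod_{m\in\ZZ}e^{1/m}\,U_m^{1/(m-1)},\qquad U_m\text{ independent and uniform on }(0,1).
\end{equation}
Its Mellin transform has poles exactly at the points $1-m$, $m\in\ZZ$. So different words give different laws, even up to dilation.

In the {\bf corner model}, the side, the roof and the wall all belong to the boundary of $R_N$, so that $r=0$, and $\ve_1=1$. Our main result is the following.

\begin{theorem}\label{thm:corner}
In the corner model, assume {\rm(H1)--(H3)}. There are numbers $\sigma_N$, with $\sigma_N/\Pi_N$ bounded away from $0$ and $\infty$, such that
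\[
\big(y^{(k)}_i/\sigma_N\big)_{i,k}\longrightarrow X^\ve
\]
in the sense of finite-dimensional distributions.
\end{theorem}

Thus the rest of the domain affects only one multiplicative constant. The same is true of the vertical steps of the wall.

\begin{corollary}
Let $0<\alpha<1$ and $\ve_k=\lceil\alpha k\rceil-\lceil\alpha(k-1)\rceil$. Take the triangular Young diagram whose rim, read from the end of the first row, is $\ve_1\dots\ve_N$ ($1$ for down, $0$ for left). In a uniformly random plane partition of this shape with entries at most $N$, the last entry of the first row, divided by a constant of order $N^\alpha$, converges in law to \eqref{first}.
\end{corollary}

Indeed, such plane partitions are tilings of a collar with the outer dots fixed at $y_j^{(N)}=N-j$, and the entry in question is $y_1^{(1)}+1$. Theorem \ref{thm:corner} applies in the same way to other shapes.

\medskip In the {\bf neck model}, $R_N$ contains a collar to the right of line $0$ and the mirror image of a collar to its left, with the same foot $O$. Their data carry superscripts $+$ and $-$. The common part of the two sides is interior to $R_N$, and the other bounding curves belong to the boundary. The two roofs thus form a cut with its tip on line $0$. We assume that every tiling has exactly $r$ dots on line $0$, with $r\ge1$ fixed. An initial run of $\rho$ zeros in $\ve^+$ produces a strip of width $\rho$ with $r$ dots per line, as in \cite{AJvM}.

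For $\Lambda^\pm>0$, the \emph{neck process} is the array whose rows $-l,\dots,k$ have, for all large $k$ and $l$, joint density proportional to
\begin{equation}\label{neck}
\psi^-_l\big(x^{(-l)}/\Lambda^-\big)\,\psi^+_k\big(x^{(k)}/\Lambda^+\big)\,
\one\{x^{(-l)}\succ\dots\succ x^{(0)}\prec\dots\prec x^{(k)}\}.
\end{equation}
Its existence is proved in Section \ref{sec:cones}.

\begin{theorem}\label{thm:neck}
In the neck model, assume {\rm(H1)--(H3)} for both collars, and that $\Pi_N^-/\Pi_N^+$ is bounded away from $0$ and $\infty$. Every subsequence has a further subsequence along which $(y_i^{(k)}/\Pi^+_N)$ converges in finite-dimensional distributions to a neck process with non-random $\Lambda^\pm\in(0,\infty)$.
\end{theorem}

Up to dilation, the only parameter left by the rest of the domain is $\Lambda^-/\Lambda^+$. It plays the part of the shift $\beta$ in the discrete tacnode kernel.

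\medskip\noindent\emph{Remark (earlier work).} For $\ve=1010\dots$, the density \eqref{dens} is, up to dilation, that of the anti-symmetric GUE minor process. Forrester and Nordenstam \cite{FN} found this process in the half-hexagon, and Gorin and Xu \cite{GX} in staircase Young tableaux. For periodic words, \eqref{first} is a product of generalized gamma variables. Banderier, Marchal and Wallner \cite{BMW} found laws of this type, with a slope-dependent exponent, for the corner entry of a triangular standard Young tableau. Tableaux of any given straight shape have an exact kernel \cite{GR}, which is not available here.

Trapezoids with a serrated side were studied in \cite{Pet,DM}, and volume-weighted tilings with oblique walls in \cite{BMRT}. Periodic weights modify turning points in a different way \cite{Mk,BB}. The rows of $X^\ve$ are built from determinants of derivative type, as in \cite{KK}.

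\medskip\noindent\emph{Remark (method and scope).} As proposed in \cite{OR} and done in \cite{AG}, we condition on a distant row. For the GUE-corners process one can then use the asymptotics of characters or of orbital integrals \cite{OV}. A general wall has no symmetry group. Our substitute is Proposition \ref{prop:H}, a concentration estimate for unitary integrals in the \emph{logarithms} of the distant row. Such integrals serve as Mellin transforms in \cite{GS}, but there the exponents form an arithmetic progression, while ours are irregular.

We do not treat walls that leave the sector, or sides with two oblique neighbours, and we do not compute $\sigma_N/\Pi_N$.

\section{Interlacing, monotonicity and a variance bound}

Let $g_k+k/2$ be the highest point of the wall on line $k$. The sector condition says that $-k\le g_k\le0$.

Consider the column of the collar between lines $k$ and $k+1$. It is a chain of triangles whose vertical edges lie alternately on the right and on the left, starting on the right at the roof. The dots remove some of these triangles. The others can be paired if and only if they form runs of even length, and the pairing is then unique. Hence tilings of the collar correspond to integer arrays with rows of length $n_k$, below the roof, such that
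\begin{equation}\label{inter}
y_i^{(k+1)}\ge y_i^{(k)}>y_{i+1}^{(k+1)},\qquad y_i^{(k)}\ge g_k.
\end{equation}
Given row $N$ (rows $\pm N$ for the neck), the array is therefore uniform subject to \eqref{inter} and, for the neck, its mirror image.

We order the \emph{cells} $(i,k)$ according to these inequalities. Going down in this order never decreases $i-|k|$. So the sets
\[
S_q=\{(i,k): i-|k|>-q\},\qquad q\ge0,
\]
are closed downwards. They are finite for the limiting words, which have infinitely many zeros.

The next two lemmas are standard; the second follows the martingale argument of \cite{CEP}.

\begin{lemma}\label{lem:mono}
Consider integer vectors subject to fixed constraints $x_u-x_v\le c_{uv}$ and to bounds $A_u\le x_u\le B_u$. Raising the bounds raises the uniform law stochastically, provided both solution sets are finite and non-empty.
\end{lemma}

\begin{proof}
If $x$ solves the first system and $x'$ the second, then $x\wedge x'$ solves the first and $x\vee x'$ the second. Apply Holley's inequality \cite{Hol}.
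\end{proof}

\begin{lemma}\label{lem:var}
In both models, for $0\le k\le N$ and $t\ge0$,
\[
\Var\#\{i:y_i^{(k)}\ge t\}\le (k+r^2)/4.
\]
\end{lemma}

\begin{proof}
We may assume that $t$ is an integer and $t\le M_N$. Fix a tiling $\mathcal T_0$, and orient the lattice edges as $\uparrow,\searrow,\swarrow$. For a tiling $\mathcal T$, let $h$ increase along an edge $e$ by
\[
\one\{e\text{ is a diagonal of a lozenge of }\mathcal T\}-\one\{e\text{ is a diagonal of a lozenge of }\mathcal T_0\}.
\]
These increments sum to zero around each triangle. So $h$ is well defined on the whole lattice once we set $h=0$ on the roof. Tilings correspond bijectively to the solutions $h$ of a system of difference constraints, and each increment takes at most two consecutive values.

Put $v_j=(j,t+j/2)$. The count equals a constant minus $h(v_k)$. Reveal $h(v_0),\dots,h(v_k)$ in turn. By Lemma \ref{lem:mono} and the invariance of the constraints under $h\mapsto h+1$, the conditional mean of $h(v_k)$ is a nondecreasing, $1$-Lipschitz function of the last value revealed. The value $h(v_0)$ ranges over an interval of length $r$. Given the past, each later value ranges over an interval of length $1$. Summing the variances of the martingale increments gives the bound.
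\end{proof}

\section{Concentration in a tilted unitary integral}

Let $\ell_1>\dots>\ell_n$, and let $H=U\operatorname{diag}(\ell)U^*$ with $U$ Haar distributed in $U(n)$. The Harish-Chandra formula \cite{HC} reads
\begin{equation}\label{HC}
\det[e^{\beta_i\ell_j}]=c_n\Delta(\beta)\Delta(\ell)I(\beta),\qquad I(\beta)=\int e^{\sum\beta_jH_{jj}}dU,\qquad c_n>0.
\end{equation}
For real $\beta$, let $\E_\beta$ be the expectation under the probability measure $e^{\sum\beta_jH_{jj}}dU/I(\beta)$. Put $\mu_j=\E_\beta H_{jj}$.

\begin{lemma}\label{lem:three}
Suppose that $\frac1n\sum_j(\ell_1-\ell_j)^2\le V$. Then:
\begin{itemize}
\item[(a)] $\mu_i-\mu_j=(\beta_i-\beta_j)\,\E_\beta|H_{ij}|^2$;
\item[(b)] $\sum_{j\ne p}\E_\beta|H_{pj}|^2\le V$ if $\beta_p=\max_j\beta_j$;
\item[(c)] $\Cov_\beta(H_{ii},H_{jj})\ge-(\beta_i-\beta_j)^{-2}$ if $\beta_i\ne\beta_j$.
\end{itemize}
\end{lemma}

\begin{proof}
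(a) By Haar invariance and complex linearity, the derivative of an entire function of $H$ in the direction $[E_{ij},H]$ has Haar mean zero. In this direction $H_{ij}$, $H_{ii}$ and $H_{jj}$ have derivatives $H_{jj}-H_{ii}$, $H_{ji}$ and $-H_{ji}$. Apply this to $H_{ij}e^{\sum\beta_mH_{mm}}$.

(b) Put $A=\ell_1-H\ge0$. Delete row and column $p$ to get $A'$, with eigenvalues $\nu_j\ge0$. Then
\begin{equation}\label{row}
2\sum_{j\ne p}|H_{pj}|^2\le\tr A^2-\sum_j\nu_j^2\le2(A^2)_{pp}.
\end{equation}
Under Haar measure the right side has mean at most $2V$. Also $\nu$ has density proportional to $|\Delta(\nu)|$ on the product of the intervals between the eigenvalues of $A$ \cite{Bar}. This density is log-supermodular, so increasing functions of $\nu$ are positively correlated \cite{KR}.

Since $\tr H$ is fixed, the tilt is proportional to $\exp\sum_{j\ne p}(\beta_p-\beta_j)A'_{jj}$. Its average over conjugations of $A'$ by $U(n-1)$ is increasing in $\nu$. Hence the tilt raises the mean of $\sum\nu_j^2$, and lowers the mean of the middle term of \eqref{row}.

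(c) By continuity, assume that the $\beta$'s are distinct. Put $v(t)=(e^{t\ell_m})_m$. Let $[u,u']$ be the determinant with columns $u$, $u'$ and $v(\beta_m)$ for $m\ne i,j$. With $v_i=v(\beta_i)$ and $G=[v_i,v_j]$, the three-term Pl\"ucker relation gives
\[
G\,\partial_i\partial_jG-\partial_iG\,\partial_jG=[v_i,v_i']\,[v_j,v_j'].
\]
By \eqref{HC}, $[v(t),v'(t)]$ is a constant times $\prod_{m\ne i,j}(t-\beta_m)^2$ times a positive function of $t$. So the right side is nonnegative, and $\partial_i\partial_j\log|G|\ge0$. By \eqref{HC} again, $\partial_i\partial_j\log|G|=\Cov_\beta(H_{ii},H_{jj})+(\beta_i-\beta_j)^{-2}$.
\end{proof}

\begin{proposition}\label{prop:H}
Let $0\le a_1\le a_2\le\cdots$ be integers, eventually strictly increasing, with $\sum_j(1+a_j)^{-1}=\infty$. Let $\E$ be the expectation for $\beta=(-a_1,\dots,-a_n)$, and put $\mu=\E H_{11}$. Then $\frac1n\sum\ell_j\le\mu\le\ell_1$. For fixed $i$, $V$ and real $t$,
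\[
\E\,e^{t(H_{ii}-\mu)}\longrightarrow1\qquad(n\to\infty),
\]
uniformly over all $\ell$ with $\frac1n\sum(\ell_1-\ell_j)^2\le V$.
\end{proposition}

\begin{proof}
By (a), the $\mu_j$ are ordered like the $\beta_j$. Their sum is $\sum\ell_j$, which gives the first claim.

Fix $t_0>0$ and let $\beta=-a+te_i$ with $|t|\le t_0$. Choose $R>i$ such that $a_R\ge a_i+t_0$ and $a$ is strictly increasing from $R$ on. Then $\beta_j\ge\beta_R$ for $j\le R$, and $\beta_j\le\beta_R-(j-R)$ for $j>R$. Let $\beta_p$ be maximal, with $p\le R$. For $j>R$, part (a) gives
\[
\mu_p-\mu_R\le\mu_p-\mu_j\le(a_j+t_0)\E_\beta|H_{pj}|^2 .
\]
Divide by $a_j+t_0$, sum over $j$ and use (b). We find that $\mu_1,\dots,\mu_R$ lie in an interval of length
\[
\delta_n=V\Big/\sum_{R<j\le n}(a_j+t_0)^{-1},
\]
and $\delta_n\to0$. Since $\tr H$ is fixed, part (c) gives
\[
\frac d{dt}\sum_{j\le R}\mu_j=-\sum_{j>R}\Cov_\beta(H_{ii},H_{jj})\le\sum_{j>R}(j-R)^{-2}\le2 .
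\]
Now $\mu_i$ is nondecreasing in $t$ and lies within $\delta_n$ of $\frac1R\sum_{j\le R}\mu_j$. It therefore varies by at most $4t_0/R+2\delta_n$ on $[-t_0,t_0]$. At $t=0$ it is within $\delta_n$ of $\mu$. Let $n\to\infty$ and then $R\to\infty$. It follows that $\mu_i=\frac d{dt}\log\E e^{tH_{ii}}$ equals $\mu+o(1)$, uniformly on $[-t_0,t_0]$. Integrate in $t$.
\end{proof}

In particular $H_{ii}-\mu\to0$ in probability, with bounded exponential moments of every order. By H\"older's inequality, for fixed $m$ and $u\in\mathbb C^m$,
\begin{equation}\label{mgf}
\E\exp\sum_{i\le m}u_i(H_{ii}-\mu)\longrightarrow1,
\end{equation}
and the left side stays bounded when the real parts of the $u_i$ are fixed.

\section{Volumes of truncated cones and the limiting processes}\label{sec:cones}

Fix an admissible word and $r\ge0$, and put $a_i=0$ for $i\le r$. Positive upper density implies $\sum(1+a_i)^{-1}=\infty$. For $k<K$, $y\in W_{n_k}$ and $x\in W_{n_K}$, let $\Vol_{k,K}(y;x)$ be the volume of the set of rows with $y\prec x^{(k+1)}\prec\dots\prec x^{(K-1)}\prec x$.

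\begin{proposition}\label{prop:vol}
To each $x\in W_{n_K}$ one can attach a number $\Lambda(x)$, homogeneous of degree one in $x$, with
\begin{equation}\label{Lam}
\frac1{n_K}\sum_j\log\frac{x_j}{\kappa_K}\le\log\Lambda(x)\le\log\frac{x_1}{\kappa_K},
\end{equation}
and constants $c_k(x)>0$, such that the following holds. For fixed $k$, $p\geq1$ and $V$, as $K\to\infty$,
\begin{equation}\label{volconv}
\big|c_k(x)\Vol_{k,K}(\Lambda(x)y;x)-\psi_k(y)\big|\le o(1)\prod_j\min(y_j^{-1/2},y_j^{-p})
\end{equation}
for almost every $y$, uniformly over all $x$ with $\frac1{n_K}\sum_j\log^2(x_1/x_j)\le V$.
\end{proposition}

\begin{proof}
Let $\Re s_i>-1$. Integrating column by column gives
\begin{equation}\label{step}
\int_{y\prec x}\det[y_j^{s_i}]\,dy=\det\Big[\frac{x_j^{s_i+1}}{s_i+1}\Big],
\end{equation}
where a last row of ones is appended on the right if $x$ is longer than $y$. Put $n=n_k$. By iteration, $\int\det[y_j^{s_i}]\Vol_{k,K}(y;x)dy$ is a positive constant times
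\[
\det[x_j^{b_i}]\prod_{i\le n}\prod_{m=k+1}^K\frac1{s_i+m-k},\qquad
b_i=\begin{cases}s_i+K-k,&i\le n,\\K-a_i,&i>n.\end{cases}
\]
Apply \eqref{HC} with $\ell_j=\log x_j$. Up to a positive constant,
\[
\Delta(b)=\Delta(s)\prod_{i\le n<j}(s_i+a_j-k).
\]
The last product cancels exactly the factors with $\ve_m=1$. Because $\tr H$ is fixed, $I(b)$ is a constant times $\E\exp\sum_{i\le n}u_iH_{ii}$, where $u_i=s_i-k+a_i$ and $\E$ is as in Proposition \ref{prop:H}.

Define $\Lambda=e^\mu/\kappa_K$. It is homogeneous and satisfies \eqref{Lam}. For a suitable $c_k(x)>0$ we obtain
\begin{multline}\label{mel}
c_k(x)\int\det[y_j^{s_i}]\Vol_{k,K}(\Lambda y;x)dy\\
=\Delta(s)\prod_{i\le n}\Big(\kappa_K^{s_i}\prod_{m\in\ZZ\cap(k,K]}\frac1{1+s_i/(m-k)}\Big)\,\E e^{\sum u_i(H_{ii}-\mu)}.
\end{multline}
By \eqref{F} and \eqref{mgf}, the right side tends to $T_k(s)$ along any sequence of rows obeying the bound $V$. Fix $\Re s_i=\gamma_i>-1$. Once $\ZZ\cap(k,K]$ has $n+1$ elements, the right side is $O(\prod(1+|s_i|)^{-2})$, uniformly in $K$. So the convergence holds in $L^1$ on this product of vertical lines.

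Extend $\Vol_{k,K}(\cdot\,;x)$ and $\psi_k$ antisymmetrically to $(0,\infty)^n$. Then \eqref{mel} and \eqref{T} are their ordinary Mellin transforms. Mellin inversion bounds the left side of \eqref{volconv} by $o(1)\prod y_j^{-\gamma_j-1}$. Take all choices of $\gamma_j\in\{-\frac12,p-1\}$.
\end{proof}

It follows that $\psi_k\ge0$ on $W_{n_k}$, and $\psi_k\not\equiv0$ by \eqref{T}. Mellin inversion also gives $\psi_k(y)=O(\prod\min(y_j^{-1/2},y_j^{-p}))$.

\begin{corollary}\label{cor:TV}
Fix outer rows that go to infinite distance and obey the bound $V$ of Proposition \ref{prop:vol}. Give the interlacing rows inside them the uniform law.
\begin{itemize}
\item[(a)] For $r=0$, $\ve_1=1$ and one outer row $x$, the first $k$ rows divided by $\Lambda(x)$ converge in total variation to the law \eqref{dens}.
\item[(b)] For two words and outer rows $x^\pm$ with $\Lambda(x^\pm)\to\Lambda^\pm\in(0,\infty)$, the rows $-l,\dots,k$ converge in total variation to the law \eqref{neck}, provided $n^+_k\le k$ and $n^-_l\le l$.
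\end{itemize}
\end{corollary}

\begin{proof}
The unnormalized densities are \eqref{dens} and \eqref{neck} with each $\psi$ replaced by a volume. Integrating the indicator over the inner rows gives at most a polynomial factor. So \eqref{volconv}, with $p$ large, gives convergence in $L^1$. It remains to see that the limits have positive mass.

In (a), by \eqref{step}, the inner rows integrate to $\det[x_j^{k-a_i}/(k-a_i)!]$. The mass is thus a positive multiple of $T_k(k-a_1,\dots,k-a_{n_k})>0$. In (b), no cell of row $k$ or row $-l$ lies in $S_0$, so no cell of one of these rows is comparable to a cell of the other. A strictly increasing function on a subset of a finite poset extends to a strictly increasing function on the poset. Hence the inner volume is positive for every choice of the two rows.
\end{proof}

Outer rows with entries in $[1,2]$, and their dilates, obey the bound with $V=1$. So \eqref{dens} and \eqref{neck} are consistent families of probability laws, and both processes exist.

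\begin{proof}[Proof of Theorem \ref{thm:process}]
Only the kernel remains. Put $\Phi_j^k(x)=x^{k-a_j}/(k-a_j)!$ for $j\le n_k$. For all $j,l\ge1$, define $\Psi_j^l$ by
\[
\int_0^\infty y^{w+l}\Psi^l_j(y)dy=\frac{c_j\,(w+1)_l}{(w+a_j)\EE(w)},\qquad c_j=\frac{(-1)^{a_j-1}\EE(-a_j)}{(a_j-1)!}.
\]
The right side is analytic for $\Re w>-l-1$. These formulas give
\[
\Phi_j^{k+1}(x)=\int_0^x\Phi_j^k,\qquad\Psi_j^l(y)=\int_y^\infty\Psi_j^{l+1},\qquad\int_0^\infty\Phi_i^K\Psi_j^K=\delta_{ij}\quad(i,j\le n_K).
\]
For the last identity, evaluate the transform at $w=-a_i$.

For $j\le n_K$, the transform of $\Psi_j^K$ is a nonzero multiple of $F_K(w+K)\prod_{i\le n_K,\,i\ne j}(w+a_i)$. Hence $\det[\Psi_i^K(x_j)]$ is proportional to $\psi_K(x)$. Also $\one\{x\prec y\}=\det[\one\{x_i\le y_j\}]$ almost everywhere, where an entry $0$ is appended to $x$ if it is shorter than $y$.

So the density of the first $K$ rows is a product of determinants with transition kernel $\one\{x\le y\}$, a source at $0$ for each level $a_j$, and Gram matrix the identity. For such a density, the Eynard--Mehta theorem \cite[Theorem 4.2]{BF} says that the points are determinantal, with kernel $\sum_{j\le n_k}\Phi_j^k(x)\Psi_j^l(y)$ minus the $(k-l)$-fold transition kernel from $y$ to $x$ when $k>l$.

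The transition kernel is the first term of \eqref{kernel}. The function $x^{z+k}\EE(z)/(z+1)_k$ has poles only at $z=-a_j$, $j\le n_k$, with residues $c_j\Phi_j^k(x)$. By Mellin inversion, the double integral in \eqref{kernel} equals the sum.
\end{proof}

We also need to know how the distant rows of $X^\ve$ are spread out.

\begin{lemma}\label{lem:apriori}
Let $X_j$ be the entries of row $K$ of $X^\ve$. With an absolute constant $C$,
\begin{gather*}
\mathbb P(X_1>e^5\kappa_K)\le Ke^{-K/2},\qquad \E\sum_j\log^2(X_j/\kappa_K)\le CK,\\
\Var\sum_j\log X_j\le C\log(K+1).
\end{gather*}
\end{lemma}

\begin{proof}
Put $n=n_K$ and $s_i=K-a_i$. The row has density $\det[x_j^{s_i}]\psi_K(x)/T_K(s)$. Multiplying the determinant by $\sum x_j^K$ gives
\[
\E\sum_jX_j^K=\sum_iT_K(s+Ke_i)/T_K(s).
\]
The $s_i$ are distinct integers in $[0,K)$. So the ratio of Vandermonde determinants in the $i$th term is at most $(2K)^{n-1}/((i-1)!(n-i)!)\le e^{4K}$ in absolute value. Moreover
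\[
\frac{F_K(s_i+K)}{F_K(s_i)}\le\kappa_K^K\prod_{m>K}\frac{e^{K/m}}{1+K/m}\le\kappa_K^Ke^{K/2}.
\]
Markov's inequality gives the first bound.

Let $f(s)=\log F_K(s)-s\log\kappa_K$. With sums over $m\in\ZZ$, $m>K$,
\[
f'(s_i)=\sum_m\Big(\frac1m-\frac1{m-a_i}\Big),\qquad f''(s_i)=\sum_m\frac1{(m-a_i)^2}.
\]
The Laplacian in $s$ multiplies $\det[x_j^{s_i}]$ by $\sum\log^2x_j$, and it annihilates $\Delta(s)$. Therefore
\begin{align*}
\E\sum_j\log^2\frac{X_j}{\kappa_K}&=\sum_i\big(f'(s_i)^2+f''(s_i)\big)+2\sum_{i<j}\frac{f'(s_i)-f'(s_j)}{s_i-s_j}\\
&=\sum_if'(s_i)^2+\sum_m\Big(\sum_i\frac1{m-a_i}\Big)^2 .
\end{align*}
Both $|f'(s_i)|$ and $\sum_i(m-a_i)^{-1}$ are at most $\sum_{q=p}^{p+K-1}q^{-1}\le2\log(1+K/p)$, with $p=s_i+1$ and $p=m-K$ respectively. The second bound follows from $\sum_{p\geq1}\log^2(1+K/p)\le K\int_0^\infty\log^2(1+1/t)dt$.

Finally, $\E\prod X_j^t=\prod F_K(s_i+t)/F_K(s_i)$. So the variance is $\sum f''(s_i)\le\sum2/(s_i+1)$.
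\end{proof}

\section{Two solvable serrated walls}

For each word, the extreme choices of $g_k$ can be solved exactly. They are the two serrated walls along the edges of the sector. Let $r=0$, let $\ve^N$ satisfy (H1), and let $\ve_1=1$. Fix the outer row $y_j^{(N)}=M-j$, with $M$ of order $N$, and take the uniform law on arrays \eqref{inter} in one of two cases:
\[
\begin{array}{lll}
(+)&g_k=0,\quad M\ge n_N,&\qquad M^*:=M+N-n_N;\\
(-)&g_k=-k,&\qquad M^*:=M.
\end{array}
\]
Put $\varsigma_N=M^*/\kappa_N$, where $\kappa_N$ is computed from $\ve^N$. This is of order $\Pi_N$.

\begin{proposition}\label{prop:solv}
In both cases $(y_i^{(k)}/\varsigma_N)\to X^\ve$ in finite-dimensional distributions.
\end{proposition}

\begin{proof}
Use the coordinate $z=y-g_k\ge0$ on line $k$. Put $\varphi_b(z)=\binom{z+b}b$ in case $(+)$, and $\varphi_b(z)=\binom zb$ in case $(-)$. Summing column by column gives the discrete form of \eqref{step}: the sum of $\det[\varphi_{s_i}(z_j)]$ over the rows $z$ that interlace with the next row $z'$ is $\det[\varphi_{s_i+1}(z'_j)]$, with a row of ones appended if $z'$ is longer.

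Fix $k$, put $n=n_k$, and let $Q(z)$ count the continuations from row $k$ to row $N$. The probability of row $z$ is proportional to $\det[\varphi_{k-a_i}(z_j)]Q(z)$. For integers $s_i\ge0$,
\[
\sum_z\det[\varphi_{s_i}(z_j)]Q(z)=\det[\varphi_{b_i}(z_j^{(N)})],
\]
where $b_i=s_i+N-k$ for $i\le n$ and $b_i=N-a_i$ for $i>n$.

The $z_j^{(N)}$ are consecutive integers. Removing a common factor from each row of the matrix on the right leaves polynomials in $b_i$ of degrees $0,\dots,n_N-1$. So its determinant is a positive constant times $\Delta(b)\prod G(b_i)/b_i!$, where
\[
G(b)=(b+M-n_N)!\ \text{ in case }(+),\qquad G(b)=\frac1{(M+N-1-b)!}\ \text{ in case }(-).
\]
In both cases $G(b+1)/G(b)\sim M^*$ for $b=N+O(1)$. As in Proposition \ref{prop:vol}, $\Delta(b)$ cancels the factors of $b_i!$ that belong to ones of the word. For some $C_N>0$ and each fixed $s$ we get
\begin{equation}\label{mom}
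C_N\sum_z\det[s_i!\,\varphi_{s_i}(z_j)]Q(z)=\varsigma_N^{\sum s_i}\big(T_k(s)+o(1)\big).
\end{equation}
Here the product in \eqref{F} formed with $\ve^N$ converges by dominated convergence, since the logarithm of its $m$th factor is $O(m^{-2})$.

The polynomial $s!\varphi_s$ is monic of degree $s$, and $\varsigma_N\to\infty$. So \eqref{mom} also holds with $\det[z_j^{s_i}]$ on the left. Consider the positive measures
\[
C_N\sum_z\Delta(z/\varsigma_N)Q(z)\,\delta_{z/\varsigma_N}.
\]
We have shown that their integrals of Schur polynomials, hence of all symmetric polynomials, converge to those of $\Delta(x)\psi_k(x)dx$.

From \eqref{F}, $F_k(p)\le\kappa_k^p\prod_{m\ge1}e^{p/m}/(1+p/m)\le C^pp!$. By \eqref{T}, the integral of $\sum x_j^p$ against the limit measure obeys a bound of the same form. So the symmetrized limit measure is determined by its moments, and we have weak convergence together with all moments.

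Now multiply by the symmetric polynomial $\det[\varphi_{k-a_i}(\varsigma_Nx_j)]/\Delta(x)$. After normalization its coefficients converge to those of $\det[x_j^{k-a_i}]/\Delta(x)$. Hence row $k$ converges to $X^{(k)}$. Given row $k$, the earlier rows are uniform on the lattice points of a polytope. The limiting polytope almost surely has non-empty interior, so these rows converge as well.
\end{proof}

\section{Proof of universality}

We prove Theorems \ref{thm:corner} and \ref{thm:neck} together. We describe the right collar and write $\Pi_N=\Pi_N^+$. The left collar is treated in the same way.

\medskip\noindent{\bf Step 1. Comparison with the solvable walls.} Assume $c\le1$ and put $J=\lfloor cN/2\rfloor$. By (H3) and Lemma \ref{lem:var}, with probability tending to one at least $J$ dots on line $N$ have $y\ge0$. Then $y_j^{(N)}\ge J-j$ for $j\le J$. We always have $y_j^{(N)}\le M_N-j$. Condition on such an outer row.

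For a lower bound, keep the cells with $k\ge1$ and $i\le n_k':=\min(k,n_k,J)$. This set is closed upwards, so the other cells impose only lower bounds on it. By Lemma \ref{lem:mono}, the kept cells dominate model $(-)$ with $M=J$ and row lengths $n_k'$. The word of this model differs from $\ve^N$ only in a bounded initial segment and at positions beyond $J$. So its scale $\varsigma_N$ is of order $\Pi_N$.

For an upper bound in the corner model, Lemma \ref{lem:mono} shows that the array is dominated by model $(+)$ with the same word and $M=M_N+2N$.

For an upper bound in the neck model, keep the cells with $k\ge0$, and also the finitely many left cells $(i,-l)$ with $i>l$. This set is closed downwards, so the other cells impose only upper bounds on it. Put
\[
\tilde y^{(-l)}_{i-l}=y_i^{(-l)}+l .
\]
The mirrored inequalities for $y$ become the unmirrored inequalities \eqref{inter} for $\tilde y$. Line $-l$ now carries $n_l^--l$ cells, and the lower bounds on the kept cells are at most a fixed constant. So the kept cells form a one-sided array whose word is $\ve^N$ preceded by a fixed finite word. Up to an additive constant, it is dominated by model $(+)$ with that word and $M=M_N+2N$.

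By Proposition \ref{prop:solv}, $(y_i^{(k)}/\Pi_N)$ is tight. Let $x$ be a subsequential limit. Its entries are nonnegative. Its right half is stochastically at most a fixed dilate of some $X^{\ve'}$. On the cells outside $S_0$, it is stochastically at least a fixed dilate of some $X^{\ve''}$. The words $\ve'$ and $\ve''$ arise from $\ve$ by changing an initial segment, and the corresponding distant rows have the same lengths as those of $x$.

\medskip\noindent{\bf Step 2. The limit is conditionally uniform.} Condition on the cells outside $S_q$. They impose only upper bounds on $S_q$, and these bounds are positive in the limit by Step 1. The wall contributes $g_k/\Pi_N\to0$. So the cells of $S_q$ are uniform on the lattice points of a polytope which, after scaling, converges to one with non-empty interior. Hence the restriction of $x$ to $S_q$ has a density.

In particular, the entries of $x$ are almost surely positive and distinct. The same lattice-point argument now applies when we condition on row $K$, or on one row on each side. It shows that the inner rows of $x$ are conditionally uniform, as in Corollary \ref{cor:TV}.

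\medskip\noindent{\bf Step 3. The limit is a mixture over scales.} From now on, let $K\to\infty$ along a sequence with $n_K\ge c'K$ for some $c'>0$. Such a sequence exists by admissibility. For the neck, use a separate sequence on each side.

Changing an initial segment of the word changes $\kappa_K$ by a bounded factor. So Step 1 and the first bound of Lemma \ref{lem:apriori} show that $x_1^{(K)}/\kappa_K$ is bounded with probability tending to one. Step 1 and the second bound show that $\E\sum_j\log^2\min(1,x_j^{(K)}/\kappa_K)=O(K)$. Therefore
\[
B_K:=\frac1{n_K}\sum_j\log^2\big(x_j^{(K)}/\kappa_K\big)\qquad\text{and}\qquad\log\big(x_1^{(K)}/\kappa_K\big)
\]
are tight.

Thus, with probability as close to one as we wish, row $K$ satisfies the hypothesis of Proposition \ref{prop:vol} for a fixed $V$. By \eqref{Lam}, $\log\Lambda(x^{(K)})$ is tight. Pass to a subsequence along which the scales converge jointly in law. By Step 2 and Corollary \ref{cor:TV}, in the corner model $x$ has the law of $\Lambda^+X^\ve$, with $\Lambda^+\in(0,\infty)$ independent of $X^\ve$. In the neck model, $x$ is a mixture of neck processes over $(\Lambda^-,\Lambda^+)\in(0,\infty)^2$.

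\medskip\noindent{\bf Step 4. The scales are not random.} Put
\[
A_K=\frac1{n_K}\sum_j\log\big(x_j^{(K)}/\kappa_K\big).
\]
We first claim that, for some non-random $d_K$,
\begin{equation}\label{AK}
A_K-d_K\longrightarrow\log\Lambda^+\quad\text{in probability.}
\end{equation}
In the corner model this follows from the variance bound in Lemma \ref{lem:apriori}.

In the neck model, let $\hat\ve$ be $\ve^+$ preceded by $r$ ones. By \eqref{F}, this shift changes all the functions $\psi_k^+$ by one fixed dilation and by constant factors. Fix the scales and compare \eqref{neck} with \eqref{dens}. The right half of the neck process has a density, depending only on $x^{(0)}$, with respect to the rows $r,r+1,\dots$ of a fixed multiple of $\Lambda^+X^{\hat\ve}$. Convergence in probability is preserved under absolute continuity. So \eqref{AK} holds conditionally on the scales, and hence unconditionally.

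Next let $A_K^L$ be $A_K$ with each logarithm truncated to $[-L,L]$. Then $|A_K-A_K^L|\le B_K/L$, and
\[
A_K^L=-L+\frac1{n_K}\int_{-L}^L\#\{j:x_j^{(K)}>\kappa_Ke^t\}\,dt .
\]
The counts are bounded and the entries of $x$ have no atoms, so the bound of Lemma \ref{lem:var} passes to the limit. By Minkowski's inequality, $A_K^L$ has standard deviation at most $L\sqrt{K+r^2}/n_K$. Taking $L=K^{1/4}$ gives $A_K-\E A_K^L\to0$ in probability. Together with \eqref{AK}, this shows that $\Lambda^+$ is almost surely constant. The same holds for $\Lambda^-$, and Theorem \ref{thm:neck} follows.

For Theorem \ref{thm:corner}, let $\sigma_N$ be a median of $y_1^{(1)}$ divided by the median of \eqref{first}. The latter is unique, because the logarithm of \eqref{first} has a log-concave density. Every subsequence has a further subsequence along which $y/\Pi_N\to\Lambda^+X^\ve$ for a constant $\Lambda^+\in(0,\infty)$. Along it, $\sigma_N/\Pi_N\to\Lambda^+$. Hence $\sigma_N/\Pi_N$ is bounded away from $0$ and $\infty$ for large $N$, and $y/\sigma_N\to X^\ve$ along the whole sequence. \qed

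\end{document}
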